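# Transport noise gives uniqueness for the energy-subcritical nonlinear Schrödinger equation on every compact 3d manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** On an arbitrary compact three-dimensional manifold, we prove that finite-energy solutions of the nonlinear Schrödinger equation with an arbitrarily weak transport noise of Kraichnan type are pathwise unique for every power $\alpha<5$. In the defocusing case they exist globally. For general manifolds, the published theory ends at $\alpha=3$, with or without noise. The proof rests on a Strichartz estimate for the random linear flow which is false for the deterministic flow on the sphere.

## 1. Introduction and main result

Let $(M,g)$ be a compact Riemannian manifold of dimension three without boundary. We study the equation
$$
du=\big(i\Delta u-i\lambda|u|^{\alpha-1}u\big)\,dt+\sum_{m}X_mu\circ d\beta_m,\qquad u(0)=u_0\in H^1(M),\tag{1.1}
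$$
on an arbitrary interval $[0,T]$. Here $\lambda=\pm1$, the $\beta_m$ are independent Brownian motions, and the $X_m$ are smooth real divergence-free vector fields. The operators $iX_m$ are symmetric, so the noise conserves the mass.

On $\mathbb R^3$, the deterministic equation is well posed in $H^1$ throughout the subcritical range $\alpha<5$. On a general compact manifold, Burq, Gérard and Tzvetkov [8] proved uniqueness for the cubic equation. Brzeźniak, Hornung and Weis [6] obtained pathwise uniqueness for $\alpha\le3$ in the presence of a random potential, following [5] and [7].

The restriction $\alpha\le 3$ has a linear origin. A Gronwall argument needs $u\in L^{\alpha-1}(0,T;L^\infty)$, whereas [8] provides
$$
\|e^{it\Delta}f\|_{L^q(0,T;L^\infty)}\lesssim\|f\|_{H^s},\qquad q\ge2,\quad s>\tfrac32-\tfrac1q .\tag{1.2}
$$
On $\mathbb S^3$, the zonal harmonics show that (1.2) fails for every $q$ if $s<1$.

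Powers above three have been reached in special geometries, such as $\mathbb S^3$, $\mathbb S^2\times\mathbb S^1$, $\mathbb T^3$ and Zoll manifolds [9, 18, 20, 23]; see [10] for the stochastic equation on tori. Under nonpositive curvature, the known gain in the Strichartz estimates is logarithmic [19]. We know of no published uniqueness theorem for any $\alpha>3$ on a general compact three-manifold.

We show that transport noise removes this restriction. Throughout, $k,K,L,N$ denote dyadic numbers $1,2,4,\dots$, and $\rho$ is the distance on $M$.

**Assumption 1.1.** There are $\theta\in(1,\frac32)$ and a partition of the indices $m$ into sets $I_k$ such that $Q_k(x,y):=\sum_{m\in I_k}X_m(x)\otimes X_m(y)$ satisfies

- (A1) $\sum_{m\in I_k}|\nabla^jX_m(x)|^2\le C_jk^{2j-2\theta}$ for all $j\ge0$;
- (A2) $|Q_k(x,y)|\le Ck^{-2\theta}(1+k\rho(x,y))^{-4}$;
- (A3) $Q_k(x,x)\ge ck^{-2\theta}g^{-1}(x)$ for some $c>0$ and all large $k$.

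The incompressible Kraichnan noise of regularity $\theta$ (compare [22]) satisfies these conditions on every $M$; see Remark 2.2. They are preserved if all $X_m$ are multiplied by a positive constant, however small.

**Theorem 1.2.** *Let Assumption 1.1 hold, $\lambda=\pm1$ and $\alpha\in(1,5)$. Then every martingale solution of (1.1) belongs almost surely to $L^q(0,T;L^\infty(M))$ for all $q<4$, and martingale solutions are pathwise unique.*

No integrability beyond finite energy is assumed of the solutions.

**Corollary 1.3.** *Let Assumption 1.1 hold, and let either $\lambda=1$, $\alpha\in(1,5)$ or $\lambda=-1$, $\alpha\in(1,\frac73)$. For all $u_0\in H^1(M)$ and $T>0$, equation (1.1) has a unique strong solution. It satisfies $\mathbb E\sup_{t\le T}\|u(t)\|_{H^1}^p<\infty$ for all $p<\infty$.*

Both results rest on a property of the solution operator $U(t)$ of the linear equation ($\lambda=0$). Put
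$$
\kappa_0:=\min\Big\{\theta-1,\ \frac3{4\theta}-\frac12\Big\}>0 .
$$

**Theorem 1.4.** *Let Assumption 1.1 hold, $q\in[2,4)$ and $s>\max\{1-\kappa_0,\frac54-\frac1q\}$. Then*
$$
\|U(\cdot)f\|_{L^q(\Omega\times(0,T);L^\infty)}\lesssim\|f\|_{H^s}.
$$
*Moreover, $\|U(t)f\|_{L^p(\Omega;L^\infty)}\lesssim t^{-1/2}\|f\|_{H^1}$ for $0<t\le T$ and $p<\infty$.*

The first estimate holds for some $s<1$, so on $\mathbb S^3$ it fails without noise. The second fails without noise on every $M$, because $H^1\not\subset L^\infty$.

Earlier regularization results for the Schrödinger equation use large non-conservative noise [2, 25], superlinear noise [4] or random dispersion [13]. Transport noise restores uniqueness for linear transport equations [16] and, when strong, delays blow-up in parabolic equations with high probability [15]. Zhang [26] showed that the Euclidean Strichartz estimates persist under gradient noise. In the linear theory, the closest idea is due to Eswarathasan and Toth [14], who proved averaged pointwise bounds for eigenfunctions deformed by random magnetic potentials.

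The proof has three parts. Consider a wave of frequency $N$.

1. Up to time $1/N$ we use the interaction Morawetz inequality of [11], which was carried over to manifolds in [17]. The noise contributes only lower order terms to it.
2. After time $1/N$, a deterministic wave may refocus. We show that the noise at a suitable scale $k\approx N^{1/(2\theta)}$ prevents this. We compare the moment equations of the flow (see [12, 1] for such equations) with those of a flow in which that part of the noise is averaged out. The error is controlled by the mass that a point source puts into a ball of radius $1/k$, which we estimate with wave packets in the spirit of [21]. Only times below $1/N$ enter, so the global geometry plays no role.
3. Two bootstrap arguments transfer the linear estimates to arbitrary finite-energy solutions.

Section 2 contains the definitions and the basic linear theory. Theorem 1.4 is proved in Section 3, and the nonlinear results in Section 4.

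## 2. Definitions and auxiliary results

We write $\|\cdot\|_p$ for the norm of $L^p(M)$, $\|\cdot\|=\|\cdot\|_2$, and $\|v\|_{H^l_N}=\|(1-N^{-2}\Delta)^{l/2}v\|$. Implicit constants may depend on $M$, $T$, the noise and fixed exponents, but not on dyadic parameters.

Let $\Pi_K=\mathbf 1_{[0,K^2]}(-\Delta)$. Fix a real $\psi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Set $u_{\le N}=\psi(N^{-2}\Delta)u$, $u_{>N}=u-u_{\le N}$ and $u_N=P_Nu=u_{\le N}-u_{\le N/2}$, with $u_{\le1/2}=0$. The semiclassical functional calculus [8, Proposition 2.1 and Corollary 2.2] gives the following.

**Lemma 2.1.** *For $x$ in a compact subset of a chart, the kernel of $P_N$ is*
$$
P_N(x,y)=N^3\chi_0(y)\int e^{iN(y-x)\cdot\xi}a_N(x,\xi)\,d\xi+O_{C^\infty}(N^{-\infty}),\tag{2.1}
$$
*where $\chi_0$ is smooth and supported in the chart, and $(a_N)$ is bounded in $C_c^\infty$. Moreover, $\|u_N\|_r\lesssim N^{3/p-3/r}\|u_N\|_p$ for $p\le r$.*

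For $K\le\infty$, let $\sum^K$ denote summation over $m\in\bigcup_{k\le K}I_k$. Since $\theta>1$, (A1) and the Cauchy–Schwarz inequality in each $I_k$ give
$$
\sum\nolimits^K|\nabla^iX_m|\,|\nabla^jX_m|\lesssim\begin{cases}1,&i+j\le2,\\ K^{i+j-2},&i+j>2.\end{cases}\tag{2.2}
$$

**Remark 2.2.** Let $\Delta_H\ge0$ be the Hodge Laplacian on one-forms, which we identify with vector fields. The Kraichnan noise has covariance $d^*d\,(1+\Delta_H)^{-\theta-5/2}$. Up to a constant, this is the sum of the operators
$$
Q_k=\int_{k^{-2}/4}^{k^{-2}}t^{\theta+3/2}e^{-t}\,d^*d\,e^{-t\Delta_H}\,dt,
$$
where the upper limit is $\infty$ for $k=1$. For $t\le1$, the $j$-th derivatives of the kernel of $d^*d\,e^{-t\Delta_H}$ are $O(t^{-(5+j)/2}(1+\rho^2/t)^{-2})$. On the diagonal this kernel is $ct^{-5/2}(\mathrm{Id}+o(1))$ with $c>0$. Both facts follow from the heat kernel expansion [3, Chapter 2]. Hence Assumption 1.1 holds if $(X_m)_{m\in I_k}$ is the image of an orthonormal basis under $Q_k^{1/2}$.

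Let $\mathcal A_K=\frac12\sum^KX_m^2\in\mathcal L(H^1,H^{-1})$, and consider the Itô equation
$$
du=(i\Delta u+\mathcal A_Ku+h)\,dt+\sum\nolimits^KX_mu\,d\beta_m.\tag{2.3}
$$

**Definition 2.3.** A *solution* of (2.3) is an adapted process with weakly continuous paths in $H^1$ which satisfies the equation in $H^{-1}$. A *martingale solution* of (1.1) consists of a filtered probability space with the usual conditions, Brownian motions $\beta_m$ on it, and a solution of (2.3) with $K=\infty$, $h=-i\lambda|u|^{\alpha-1}u$ and $u(0)=u_0$. It is *strong* if it is adapted to the Brownian filtration. *Pathwise uniqueness* means that two solutions with the same filtration, noise and datum are indistinguishable.

We will also meet equations of the form
$$
dv=\Big(i\Delta v+\mathcal A_Kv+b+\sum\nolimits^KX_mb_m\Big)dt+\sum\nolimits^K(X_mv+b_m)\,d\beta_m.\tag{2.4}
$$
The $X_m$ are skew-symmetric. Itô's formula in $H^1\subset L^2\subset H^{-1}$ [24, Theorem 4.2.5] therefore gives
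$$
d\|v\|^2=\Big(2\operatorname{Re}\langle v,b\rangle+\sum\nolimits^K\|b_m\|^2\Big)dt+2\sum\nolimits^K\operatorname{Re}\langle v,b_m\rangle\,d\beta_m.\tag{2.5}
$$
If $u$ solves (2.3) and $P$ is a deterministic operator, possibly depending on time, then $v=Pu$ solves (2.4) with
$$
b_m=[P,X_m]u,\qquad b=Ph+[\partial_t-i\Delta,P]u+\tfrac12\sum\nolimits^K[[P,X_m],X_m]u.\tag{2.6}
$$

**Lemma 2.4.** *Let $p\in[2,\infty)$, $K\le\infty$, $f\in H^1$, and let $h\in L^p(\Omega;L^2(0,T;H^1))$ be adapted.*

*a) Equation (2.3) has a unique solution with $u(0)=f$, and*
$$
\|u\|_{L^p(\Omega;L^\infty_tH^1)}\lesssim\|f\|_{H^1}+\|h\|_{L^p(\Omega;L^1_tH^1)}.
$$
*If $K<\infty$, then, with $\mathscr L$ denoting the Lie derivative,*
$$
\begin{aligned}
d\|\nabla u\|^2={}&\Big(2\operatorname{Re}\langle\nabla u,\nabla h\rangle+\tfrac12\sum\nolimits^K\!\int(\mathscr L_{X_m}^2g^{-1})(du,d\bar u)\Big)dt\\
&-\sum\nolimits^K\!\int(\mathscr L_{X_m}g^{-1})(du,d\bar u)\,d\beta_m.
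\end{aligned}\tag{2.7}
$$
*For $h=0$ we write $u(t)=U_K(t)f$ and $U=U_\infty$. Almost surely, $\|U_K(t)f\|=\|f\|$.*

*b) For smooth $f$, $K\le N$ and $l\in\mathbb N$, we have $\|U_K(\cdot)f\|_{L^p(\Omega;L^\infty_tH^{2l}_N)}\lesssim\|f\|_{H^{2l}_N}$.*

*c) For $K<L\le\infty$, we have $\|U_L(t)f-U_K(t)f\|_{L^p(\Omega;L^2)}\lesssim t^{1/2}K^{-\theta}\|f\|_{H^1}$.*

*Proof.* Uniqueness and mass conservation follow from (2.5).

Let $K\le N$ and $P=(1-N^{-2}\Delta)^l$. The operators $[P,X_m]$ and $[[P,X_m],X_m]$ are polynomials of degree at most $2l$ in $N^{-1}\nabla$. Their coefficients are bounded by finite sums of terms
$$
N^{-(j-1)_+}|\nabla^jX_m|\qquad\text{and}\qquad N^{-(i+j-2)_+}|\nabla^iX_m||\nabla^jX_m|,
$$
respectively. By (2.2), the terms in (2.6) satisfy $\|b-Ph\|^2+\sum^K\|b_m\|^2\lesssim\|Pu\|^2$. Now (2.5) and the Burkholder and Gronwall inequalities give the bound in b). The same computation applies to the Galerkin projections of (2.3), since a spectral projection commutes with $P$ and only decreases the Itô term. This yields solutions that are smooth in space when $K<\infty$ and $f,h$ are smooth.

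For these solutions, (2.7) follows by applying twice the identity
$$
2\operatorname{Re}\int B(du,d\overline{X_mu})=-\int(\mathscr L_{X_m}B)(du,d\bar u),
$$
valid for real symmetric tensors $B$. By (2.2), we obtain the bound in a) uniformly in $K$. Linearity and density extend a) to general $f,h$ for $K<\infty$.

Let $u^K,u^L$ be solutions with the same $f,h$, and let $K<L<\infty$. The difference $v=u^L-u^K$ solves (2.4) at level $L$. Here $b_m=X_mu^K$ for the additional indices, $b_m=0$ otherwise, and $b=-\frac12\sum X_mb_m$. By (A1),
$$
|\langle v,b\rangle|+\sum\|b_m\|^2\lesssim K^{-2\theta}\big(\|u^K\|_{H^1}^2+\|u^L\|_{H^1}^2\big).
$$
Thus (2.5) gives c). It also shows that $u^K$ converges in $L^p(\Omega;C([0,T];L^2))$, and the limit settles the case $K=\infty$. ∎

We extend $U(t)$ to $L^2$ by isometry. For a stopping time $\sigma$, let $U(t,\sigma)$ be the solution map started at $\sigma$. By the strong Markov property, each estimate for $U$ holds for $U(\sigma+\cdot,\sigma)$ conditionally on $\mathcal F_\sigma$.

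Suppose that $u$ solves (2.3) with $K=\infty$ up to a stopping time $\zeta$, and that $h$ is bounded in $H^{-1}$ and belongs to $L^1_tL^2$. Then
$$
u(t)=U(t,\sigma)u(\sigma)+\int_\sigma^tU(t,s)h(s)\,ds,\qquad\sigma\le t\le\zeta.\tag{2.8}
$$
For the forcing $\Pi_Lh$, this follows from the stochastic Fubini theorem and uniqueness. By (2.5), replacing $\Pi_Lh$ by $h$ changes each side by at most $\int\|h-\Pi_Lh\|\,ds$ in $L^2$, which tends to zero.

For $k\le K<\infty$, we also use the partially averaged flow
$$
V(t)f:=\mathbb E\big[U_K(t)f\,\big|\,\beta_m,\ m\notin I_k\big].
$$
It solves (2.3) with $h=0$ and with the stochastic integrals for $m\in I_k$ deleted. Consequently,
$$
\frac d{dt}\|V(t)f\|^2=-\sum_{m\in I_k}\|X_mV(t)f\|^2.\tag{2.9}
$$

For a random function $v$, let $\mu[v]=\mathbb E[v^{\otimes n}\otimes\bar v^{\otimes n}]$, a function on $M^{2n}$. For smooth $f$, Itô's formula gives
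$$
\partial_t\mu[U_Kf]=\mathcal G\,\mu[U_Kf],\qquad\partial_t\mu[Vf]=(\mathcal G-\mathcal B)\,\mu[Vf],\tag{2.10}
$$
where, with superscripts indicating the variable,
$$
\mathcal G=i\sum_{j\le n}\Delta^{(j)}-i\sum_{j>n}\Delta^{(j)}+\frac12\sum\nolimits^K\Big(\sum_{j=1}^{2n}X_m^{(j)}\Big)^2,\qquad\mathcal B=\sum_{m\in I_k}\sum_{j<l}X_m^{(j)}X_m^{(l)}.
$$

**Lemma 2.5.** *Let $f_1,f_2$ be smooth and $S\in\{U_K,U,V\}$. Then*
$$
\mathbb E\Big|\int f_2\,S(t)f_1\Big|^{2n}=\mathbb E\Big|\int f_1\,S(t)f_2\Big|^{2n}.
$$

*Proof.* The operators $\mathcal G$ and $\mathcal B$ are symmetric for the bilinear pairing on $M^{2n}$. For $S=U_K$ or $V$, it follows that $\int\mu[S(s)f_1]\,\mu[S(t-s)f_2]$ is independent of $s$. Compare $s=0$ and $s=t$. For $U$, let $K\to\infty$. ∎

## 3. Strichartz estimates

The estimates of this section follow from Lemma 2.1 when $N$ is bounded, so we assume that $N$ is large.

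**Lemma 3.1.** *Let $u$ solve (2.3) with $K=\infty$ and $h\in L^2_tH^{-1}$ almost surely. Let $\zeta$ be a stopping time bounded by a number $T_0\le T$, and put $\Theta=\sup_{t\le\zeta}\min\{\|u(t)\|,N^{-1}\|u(t)\|_{H^1}\}$. Then*
$$
\mathbb E\int_0^\zeta\|u_N\|_4^4\,dt\lesssim(N+N^2T_0)\,\mathbb E\,\Theta^4+N\,\mathbb E\Big[\Theta^3\int_0^\zeta\|P_Nh\|\,dt\Big].
$$

*Proof. Step 1: commutators.* Let $\mathbf X_m=X_m^{(1)}+X_m^{(2)}$ on $M\times M$. Near the diagonal, in coordinates $(x,z)=(x,y-x)$,
$$
\mathbf X_m=X_m(x)\cdot\partial_x+(X_m(x+z)-X_m(x))\cdot\partial_z.
$$
By (2.2), the maps $x\mapsto(X_m(x))_m\in\ell^2$ and $\sum_mX_m\cdot\partial X_m$ are Lipschitz. Therefore, pointwise,
$$
|\partial_x^i\partial_z^j\phi|\le w|z|^{-j}\ \ (i+j\le2)\quad\Longrightarrow\quad\Big(\sum_m|\mathbf X_m\phi|^2\Big)^{1/2}+\Big|\sum_m\mathbf X_m^2\phi\Big|\lesssim w.\tag{3.1}
$$

The kernels of $[P_N,X_m]$ and $[[P_N,X_m],X_m]$ are $-\mathbf X_mP_N(x,y)$ and $\mathbf X_m^2P_N(x,y)$. By (2.1), we may apply (3.1) to $P_N(x,y)$ and to $N^{-1}\nabla P_N(x,y)$ with $w=N^3(1+N\rho)^{-6}$. Both commutators annihilate constants, so their kernels may be integrated against $u(y)-u(x)$ instead of $u(y)$. We also have
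$$
\iint w\,|u(y)-u(x)|^2\lesssim\min\{\|u\|^2,N^{-2}\|\nabla u\|^2\}.
$$
Hence $v=u_N$ solves (2.4) with
$$
\|v\|_{H^1_N}^2+\|b-P_Nh\|^2+\sum_m\|b_m\|_{H^1_N}^2\lesssim\Theta^2.\tag{3.2}
$$

*Step 2: the weight.* Let $a$ be $(\rho^2+N^{-2})^{1/2}$ times a fixed cutoff to a small neighbourhood of the diagonal, and let $Z=\nabla a$ on $M\times M$. Write $\boldsymbol\Delta$ for the Laplacian of $M\times M$. The coefficients of $Z$ satisfy the hypothesis of (3.1) with $w\lesssim1$. Together with (2.2), this gives
$$
|Z|+\sum_m|[Z,\mathbf X_m]|^2+\Big|\sum_m[[Z,\mathbf X_m],\mathbf X_m]\Big|\lesssim1,\qquad|\operatorname{div}Z|\lesssim N.\tag{3.3}
$$

Near the diagonal, the second variation formula gives $\nabla^2\rho\ge-C\rho$. There $a$ is an increasing, convex, $1$-Lipschitz function of $\rho$, so $\nabla^2a\ge-C$ everywhere.

The function $r=\rho^2$ is smooth near the diagonal, with $|\nabla r|^2=8r$ and $\boldsymbol\Delta r=12+e$, where $e$ is smooth and $O(r)$. Thus
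$$
\boldsymbol\Delta\phi(r)=2(4r\phi''+6\phi')+e\phi',
$$
and the bracket is the radial Laplacian of $\mathbb R^3$. It follows that $-\boldsymbol\Delta^2a=60N^{-4}a^{-7}+O(a^{-1})$ near the diagonal. Altogether,
$$
\nabla^2a\ge-C,\qquad-\boldsymbol\Delta^2a\ge cN^3\mathbf 1_{\{\rho\le1/N\}}-CN.\tag{3.4}
$$

*Step 3: Itô's formula.* The function $\Psi=v\otimes v$ solves (2.4) on $M\times M$, with $\mathbf X_m$ in place of $X_m$ and with
$$
\mathbf b_m=b_m\otimes v+v\otimes b_m,\qquad\mathbf b=b\otimes v+v\otimes b+\sum_mb_m\otimes b_m.
$$
Let $A=-i(Z+\frac12\operatorname{div}Z)$. The quantity $\langle A\Psi,\Psi\rangle$ is a polynomial in the finite-dimensional process $v$ and is $O(N\Theta^4)$. Its drift is
$$
\begin{aligned}
&2\int\nabla^2a(\nabla\Psi,\nabla\bar\Psi)-\frac12\int\boldsymbol\Delta^2a\,|\Psi|^2+2\operatorname{Re}\langle A\Psi,\mathbf b\rangle\\
&\quad+\sum_m\Big(\tfrac12\langle[[A,\mathbf X_m],\mathbf X_m]\Psi,\Psi\rangle+2\operatorname{Re}\langle[A,\mathbf X_m]\Psi,\mathbf b_m\rangle+\langle A\mathbf b_m,\mathbf b_m\rangle\Big).
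\end{aligned}
$$
The commutators have the same form as $A$, with $Z$ replaced by the brackets in (3.3). Integration by parts removes their divergence terms. By (3.2)–(3.4), the drift is at least
$$
cN^3\iint_{\rho\le1/N}|v(x)|^2|v(y)|^2-CN^2\Theta^4-CN\Theta^3\|P_Nh\|.
$$
Finally, $v$ is reproduced by a kernel of the form (2.1), so $|v(x)|^2\lesssim\int w(x,y)|v(y)|^2dy$. Covering $M$ by balls of radius $1/(2N)$, we see that the first term dominates a multiple of $\|v\|_4^4$. We localize the martingale part, integrate and take expectations. ∎

We now turn to the effect of the noise. Fix a small $\varepsilon>0$ and a point $x_0\in M$, and set
$$
\tau=N^{-1-2\varepsilon},\qquad K\eqsim N^{1-\varepsilon},\qquad G=P_N(x_0,\cdot).
$$
All bounds below are uniform in $x_0$. We call a random quantity *negligible* if it is $O(N^{-A})$ in $L^p(\Omega)$ for all $A,p<\infty$. For a quantity bounded by a fixed power of $N$, it suffices to check $p=2$.

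Use coordinates centred at $x_0$, and insert in (2.1) a smooth partition of unity in $\xi$ at scale $N^{-1/2}$. Up to a negligible error, $G=\sum_\xi G_\xi$, where $\xi$ runs through a bounded subset of $N^{-1/2}\mathbb Z^3$ and
$$
G_\xi(x)=N^{3/2}\chi_0(x)e^{iNx\cdot\xi}\phi_\xi(N^{1/2}x).
$$
The $\phi_\xi$ are bounded in the Schwartz space. Let $(x_\xi(s),\eta_\xi(s))$ be the trajectory of the Hamiltonian $N|\eta|_g^2$ starting at $(x_0,\xi)$. Thus $x_\xi(s)=\exp_{x_0}(2Ns\,\xi^\sharp)$.

**Lemma 3.2.** *Let $N^{-1/2}\le R\le1$, $L\le NR$ and $s\le\tau$. The $L^2$-norm of $U_L(s)G_\xi$ outside the ball $B(x_\xi(s),N^\varepsilon R)$ is negligible.*

*Proof.* Let $\chi$ be a cutoff in the chart, equal to $1$ near $x_0$. For $j=1,2,3$, put
$$
Y_0=\frac{1-\chi}R,\qquad Y_j=\frac{\chi x_j-x_{\xi,j}(s)}R,\qquad Y_{3+j}=\frac{-i\chi N^{-1}\partial_j-\eta_{\xi,j}(s)}R.
$$
Let $\mathcal D$ be the class of polynomials in $N^{-1}\nabla$ whose coefficients satisfy $|\nabla^jc|\lesssim(NR)^j$ for all $j$. It is closed under products and under commutation with the $Y_j$.

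The operator $N^{-1}[\partial_s-i\Delta,RY_j]$ is a polynomial in $N^{-1}\nabla$ with coefficients bounded in $C^\infty$. By Hamilton's equations, its semiclassical principal symbol vanishes at $(x_\xi(s),\eta_\xi(s))$. Taylor's formula therefore gives
$$
[\partial_s-i\Delta,Y_j]\in N\mathcal D+N\sum_i\mathcal DY_i.
$$
Next, the coefficients of $R[Y_j,X_m]$ are linear in $X_m$ and $\nabla X_m$. Those of $R[[Y_j,X_m],X_m]$ are quadratic in $X_m$ with at most two derivatives in total. By (2.2) and $L\le NR$, the first family belongs to $\mathcal D$ with $\ell^2$-valued coefficients, and the sum $\sum^L$ of the second belongs to $\mathcal D$.

Fix $l$, and let $W,W'$ run over the products of at most $l$ factors $Y_j$. The Leibniz rule and $R^{-2}\le N$ yield
$$
[\partial_s-i\Delta,W],\ \ \sum\nolimits^L[[W,X_m],X_m]\in N\sum_{W'}\mathcal DW',\qquad([W,X_m])_m\in N^{1/2}\sum_{W'}\mathcal DW',
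$$
the last with $\ell^2$-valued coefficients.

By interpolation, $P\in\mathcal D$ satisfies $\|Pv\|\lesssim N^\varepsilon\|v\|+N^{-A}\|v\|_{H^j_N}$ for any $A$, provided $j$ is large. For $v=W'U_L(s)G_\xi$, the last term is controlled by Lemma 2.4 b). Put $\mathcal E(s)=\sum_W\mathbb E\|WU_L(s)G_\xi\|^2$. Then (2.5) and (2.6) give
$$
\mathcal E'\lesssim N^{1+2\varepsilon}\mathcal E+1.
$$
Since $R\ge N^{-1/2}$, we have $\mathcal E(0)\lesssim N^{3/2}$, and hence $\mathcal E(s)\lesssim N^{3/2}$ for $s\le\tau$. Finally, $\rho(\cdot,x_\xi(s))/R\lesssim\sum_{j\le3}|Y_j|$. The expected mass outside the ball is thus $O(N^{3/2-2\varepsilon l})$ for every $l$. ∎

**Lemma 3.3.** *Let $B$ be a ball of radius $r\in[N^{-1/2},K/N]$, let $s\in[\tau/2,\tau]$ and $p<\infty$. Then*
$$
\|U_K(s)G\|_{L^p(\Omega;L^2(B))}\lesssim N^{5\varepsilon}\big((Nr)^{3/2}+N^{2-\theta}\big).
$$

*Proof.* Let $L_0$ be the least dyadic number with $L_0\ge Nr$, and write
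$$
U_K=U_{L_0}+\sum_{L_0<L\le K}(U_L-U_{L/2}).
$$
For $L_0\le L\le K$, let $G^L$ be the sum of those $G_\xi$ for which $\rho(x_\xi(s),B)\le N^\varepsilon L/N$. By Lemma 3.2 with $R=L/N$, we may replace $G$ by $G^L$ in the term with index $L$, at a negligible cost in $L^2(B)$.

Since $Ns\eqsim N^{-2\varepsilon}$ is small, we have $\rho(x_\xi(s),x_{\xi'}(s))\gtrsim N^{-2\varepsilon}|\xi-\xi'|$. The $\xi$ occurring in $G^L$ therefore lie in a ball of radius $O(N^{3\varepsilon}L/N)$. Plancherel's theorem gives $\|G^L\|_{H^1_N}\lesssim N^{5\varepsilon}L^{3/2}$. By mass conservation and Lemma 2.4 c), the norm in question is at most a constant times
$$
N^{5\varepsilon}\Big(L_0^{3/2}+\sum_{L\le N}\tau^{1/2}L^{-\theta}NL^{3/2}\Big).
$$
As $\theta<\frac32$, the sum is $O(N^{2-\theta})$. ∎

The next estimate is the key to the paper. It improves Bernstein's inequality by more than half a derivative.

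**Proposition 3.4.** *Let $\kappa<\kappa_0$, $p<\infty$ and $N^{-1}\le t\le T$. Then*
$$
\|P_NU(t)f\|_{L^p(\Omega;L^\infty)}\lesssim N^{-\kappa}\min\{N\|f\|,\|f\|_{H^1}\}.
$$

*Proof. Step 1: reductions.* By the Markov property and Lemma 2.4 a), it suffices to prove the bound at time $\tau$, for smooth $f$. We first show that, for $\|f\|=1$ and all $n$,
$$
\Big\|\int f\,U_K(\tau)G\Big\|_{L^{2n}(\Omega)}\lesssim N^{1-\kappa_0+C\varepsilon},\tag{3.5}
$$
with an absolute constant $C$.

Choose $k$ with $k^{2\theta}\eqsim N^{1-5\varepsilon}$. Then $k\le N^{1/2}$ and $\tau K^2k^{-2\theta}\eqsim N^\varepsilon$. Let $V$ be the flow averaged over $I_k$, driven by an independent copy of the noise. For $0\le s\le\tau/2$, put
$$
v_s=V(s)f,\qquad w_s=U_K(\tau-s)G,\qquad\varphi(s)=\mathbb E\Big|\int v_sw_s\Big|^{2n}=\int\mu[v_s]\,\mu[w_s].
$$
The left side of (3.5) is $\varphi(0)^{1/(2n)}$.

*Step 2: $\varphi(\tau/2)$ is negligible.* Let $e$ be a real normalized eigenfunction of $-\Delta$ with eigenvalue at most $K^2$. By Lemma 2.5, and Lemma 2.4 b) at scale $K$,
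$$
\Big\|\int e\,U_K(s)G\Big\|_{L^2(\Omega)}=\|P_NU_K(s)e\,(x_0)\|_{L^2(\Omega)}\lesssim N^{3/2}(K/N)^{2l}
$$
for every $l$. There are $O(K^3)$ such eigenfunctions in an orthonormal basis, so $\|\Pi_KU_K(s)G\|$ is negligible for $s\le\tau$.

Let $w=w_{\tau/2}$ and $y(s)=\mathbb E\|V(s)w\|^2$. By (2.9) and (A3),
$$
y'\le-ck^{-2\theta}K^2\big(y-\mathbb E\|\Pi_KV(s)w\|^2\big).
$$
Jensen's inequality and the Markov property bound the last expectation by $\mathbb E\|\Pi_KU_K(\tau/2+s)G\|^2$. Since $\tau K^2k^{-2\theta}\eqsim N^\varepsilon$, it follows that $\|V(\tau/2)w\|$ is negligible. Applying Lemma 2.5 conditionally on $w$ gives
$$
\varphi(\tau/2)=\mathbb E\Big|\int f\,V(\tau/2)w\Big|^{2n},
$$
which is negligible.

*Step 3: the derivative of $\varphi$.* By (2.10), $\varphi'(s)=-\int\mu[v_s]\,\mathcal B\mu[w_s]$. Hölder's inequality gives
$$
|\varphi'(s)|\lesssim\varphi(s)^{1-1/n}\|S_s\|_{L^n(\Omega)},\qquad S_s:=\sum_{m\in I_k}\Big|\int v_s\,X_mw_s\Big|^2.\tag{3.6}
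$$
Cover $M$ by balls $B$ of radius $1/k$ with bounded overlap. By (A2), Schur's test and the Cauchy–Schwarz inequality,
$$
S_s\lesssim k^{-2\theta}\sum_B\|v_s\nabla w_s\|_{L^1(B)}^2\le k^{-2\theta}\sum_B\|v_s\|_{L^2(B)}^2\|\nabla w_s\|_{L^2(B)}^2.
$$
Since $\|v_s\|\le1$ and $v_s$ is independent of $w_s$,
$$
\|S_s\|_{L^n(\Omega)}\lesssim k^{-2\theta}\max_B\|\nabla w_s\|^2_{L^{2n}(\Omega;L^2(B))}.
$$

Cut $w_s$ off to $2B$, interpolate, and use Lemma 2.4 b). This bounds $\|\nabla w_s\|_{L^2(B)}$ by $CN^{1+\varepsilon}\|w_s\|_{L^2(2B)}$ plus a negligible term. We now integrate (3.6) and apply Lemma 3.3 with $r=2/k$:
$$
\varphi(0)^{1/n}\lesssim1+\tau k^{-2\theta}N^{2+12\varepsilon}\big((N/k)^3+N^{4-2\theta}\big)\lesssim N^{C\varepsilon}\big(N^{3-\frac3{2\theta}}+N^{4-2\theta}\big).
$$
By the definition of $\kappa_0$, this is (3.5).

*Step 4: conclusion.* By Lemma 2.4 c),
$$
\|(U-U_K)(\tau)G\|_{L^{2n}(\Omega;L^2)}\lesssim\tau^{1/2}K^{-\theta}N^{5/2}\lesssim N^{2-\theta+C\varepsilon}.
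$$
So (3.5) also holds for $U$. By Lemma 2.5, it then bounds $P_NU(\tau)f(x_0)$ in $L^{2n}(\Omega)$. Integrate the $2n$-th power over $x_0$ and use $\|u_N\|_\infty\lesssim N^{3/(2n)}\|u_N\|_{2n}$. Taking $\varepsilon$ small and $n$ large proves the bound by $N^{1-\kappa}\|f\|$ for every $\kappa<\kappa_0$.

For the other bound, apply this to $(1-\Pi_K)f$, whose norm is at most $K^{-1}\|f\|_{H^1}$. For the remaining part, Lemma 2.4 b) at scale $K$ and Lemma 2.4 c) give
$$
\|P_NU(\tau)\Pi_Kf\|_{L^p(\Omega;L^\infty)}\lesssim N^{3/2}\big((K/N)^{2l}+\tau^{1/2}K^{-\theta}\big)\|f\|_{H^1}\lesssim N^{1-\theta+C\varepsilon}\|f\|_{H^1}.
$$
Since $\varepsilon$ is arbitrarily small, the proof is complete. ∎

*Proof of Theorem 1.4.* Lemma 3.1 with $h=0$ and $T_0=1/N$, together with Lemmas 2.1 and 2.4 a), yields
$$
\mathbb E\int_0^{1/N}\|P_NU(t)f\|_\infty^4\,dt\lesssim\min\{N\|f\|,\|f\|_{H^1}\}^4.
$$
We use Hölder's inequality on $[0,1/N]$ and Proposition 3.4 on $[1/N,T]$. With the norm
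$$
\|f\|_{(N)}:=\inf\{\|f_1\|_{H^1}+N\|f_2\|:\ f=f_1+f_2\},
$$
we obtain, for $2\le q<4$ and $0<\delta<\min\{\kappa_0,\frac1q-\frac14\}$,
$$
\|P_NU(\cdot)f\|_{L^q(\Omega\times(0,T);L^\infty)}\lesssim N^{-\delta}\|f\|_{(N)}.\tag{3.7}
$$
Since $\|f\|_{(N)}\lesssim N^{1-s}\|f\|_{H^s}$ for $0\le s\le1$, summation over $N$ proves the first claim. For the second, use Proposition 3.4 for $N\ge1/t$ and $\|u_N\|_\infty\lesssim N^{1/2}\|u\|_{H^1}$ for $N<1/t$. ∎

## 4. Uniqueness and existence

Fix $q\in[3,4)$. In order to cover truncated nonlinearities as well, we consider any $F\in C^1(\mathbb R^2;\mathbb R^2)$ with
$$
F(0)=0,\qquad|F'(z)|\le C_F(1+|z|^q).\tag{4.1}
$$

**Proposition 4.1.** *Let $u$ solve (2.3) with $K=\infty$ and $h=-iF(u)$. Let $\zeta\le T$ be a stopping time such that $\|u(t)\|_{H^1}\le E$ for $t\le\zeta$. Then*
$$
\mathbb E\int_0^\zeta\|u\|_\infty^q\,dt\le C,
$$
*where $C$ depends on $u$, $\zeta$ and $F$ only through $E$ and $C_F$.*

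*Proof.* All time integrals are over $[0,\zeta]$. There $h$ is bounded in $L^{6/5}\subset H^{-1}$.

*Step 1: a preliminary bound.* Let $n_N=N^3\,\mathbb E\int\|u_N\|_4^4$. By Lemma 2.1,
$$
\mathbb E\int\|u_N\|_\infty^4\lesssim n_N\lesssim N^2.
$$
We claim that $n_N\lesssim N$. Lemma 3.1 with $\Theta\le E/N$ gives
$$
n_N\lesssim N+N\,\mathbb E\int\|P_NF(u)\|.
$$
By (4.1), we have $\|F(u_{\le N})\|_{H^1}\lesssim1+\|u_{\le N}\|_\infty^q$ and
$$
|F(u)-F(u_{\le N})|\lesssim(1+|u_{\le N}|^q)|u_{>N}|+|u_{>N}|^{q+1}.
$$
Moreover, $P_N$ maps $L^{6/5}$ to $L^2$ with norm $O(N)$. With $r=\frac65(q+1)\in(4,6)$, we get
$$
n_N\lesssim N+\mathbb E\int\|u_{\le N}\|_\infty^q+N^2\,\mathbb E\int\|u_{>N}\|_r^{q+1}.\tag{4.2}
$$
Lemma 2.1 and $\|u_L\|\lesssim L^{-1}$ give
$$
\|u_L\|_r^{q+1}\lesssim\big(L^{\frac34-\frac3r}\|u_L\|_4\big)^4\big(L^{\frac12-\frac3r}\big)^{q-3}=L^{\frac q2-1}\|u_L\|_4^4.
$$

Suppose that $n_L\lesssim L^\gamma$ for all $L$, with $\gamma\in[1,2]$. Then $\mathbb E\int\|u_L\|_r^{q+1}\lesssim L^{q/2-4+\gamma}$, and this exponent is negative. The triangle inequality in (4.2) yields
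$$
n_N\lesssim N+N^{\gamma q/4}+N^{\gamma-(2-q/2)}.
$$
So $\gamma$ can be replaced by $\max\{1,\gamma-(1-q/4)\}$. Starting from $\gamma=2$, we reach $\gamma=1$ in finitely many steps. In particular,
$$
B_N:=1+\mathbb E\int\|u_{\le N}\|_\infty^q\lesssim N^{q/4}.\tag{4.3}
$$

*Step 2: the nonlinearity in the norm $\|\cdot\|_{(N)}$.* Write
$$
F(u)=F(u_{\le N})+\sum_{L>N}\big(F(u_{\le L})-F(u_{\le L/2})\big).
$$
Estimating the first term in $H^1$ and the others in $L^2$, we find
$$
\mathbb E\int\|h\|_{(N)}\lesssim\sum_{L\ge N}\frac NL\,B_L.\tag{4.4}
$$
The series converges by (4.3). Hence $h\in L^1(0,\zeta;L^2)$, and (2.8) is available.

*Step 3: a random partition of the time interval.* Fix $N$, and define
$$
\sigma_j=\zeta\wedge\inf\Big\{t:\int_0^t\|h\|_{(N)}\,ds\ge j\Big\},\qquad j\ge0.
$$
We apply (2.8) on each interval $[\sigma_j,\sigma_{j+1}]$ and estimate the $q$-th power of the $L^q_tL^\infty$-norm of $u_N$ there.

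Since $\|u(\sigma_j)\|_{H^1}\le E$, estimate (3.7) bounds the expected sum of the homogeneous terms by a constant times
$$
N^{-\delta q}\sum_j\mathbb P(\sigma_j<\zeta)\le N^{-\delta q}\Big(1+\mathbb E\int\|h\|_{(N)}\Big).
$$

For the integral terms, let $\Gamma(s)=\|P_NU(\cdot,s)h(s)\|_{L^q(s,T;L^\infty)}$. Since $\int_{\sigma_j}^{\sigma_{j+1}}\|h\|_{(N)}\le1$, Minkowski's and Hölder's inequalities bound the $j$-th contribution by
$$
\Big(\int_{\sigma_j}^{\sigma_{j+1}}\Gamma\,ds\Big)^q\le\int_{\sigma_j}^{\sigma_{j+1}}\Gamma^q\,\|h\|_{(N)}^{1-q}\,ds,
$$
where the integrand is zero if $h(s)=0$. By (3.7), we have $\mathbb E[\Gamma(s)^q\,|\,\mathcal F_s]\lesssim N^{-\delta q}\|h(s)\|_{(N)}^q$. Summing over $j$ and using (4.4), we arrive at
$$
\mathbb E\int\|u_N\|_\infty^q\lesssim N^{-\delta q}\sum_{L\ge N}\frac NL\,B_L.\tag{4.5}
$$

*Step 4: iteration.* If $B_L\lesssim L^\gamma$ with $\gamma\in[0,1)$, the right side of (4.5) is $O(N^{\gamma-\delta q})$. Hence $B_N\lesssim N^{\max\{0,\gamma-\delta\}}$. Starting from (4.3), we find after finitely many steps that $B_N$ is bounded. Fatou's lemma completes the proof. ∎

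*Proof of Theorem 1.2.* Take any $q$ with $\max\{3,\alpha-1\}\le q<4$. Then $F(z)=\lambda|z|^{\alpha-1}z$ satisfies (4.1). For a solution $u$ and $E>\|u_0\|_{H^1}$, let
$$
\zeta_E=T\wedge\inf\{t:\|u(t)\|_{H^1}>E\}.
$$
By weak continuity, $\|u\|_{H^1}\le E$ on $[0,\zeta_E]$, and almost surely $\zeta_E=T$ for large $E$. Proposition 4.1 shows that $u\in L^q(0,T;L^\infty)$ almost surely.

Let $v$ be a second solution with the same noise and datum. By (2.5), the noise drops out of the equation for $\|u-v\|^2$, and
$$
\frac d{dt}\|u-v\|^2\lesssim\big(1+\|u\|_\infty^q+\|v\|_\infty^q\big)\|u-v\|^2.
$$
Gronwall's lemma, applied to each path, gives $u=v$. ∎

*Proof of Corollary 1.3. Step 1: approximation.* Let $\phi$ be smooth, nondecreasing and concave on $[0,\infty)$, with $\phi(r)=r$ for $r\le1$ and $\phi$ constant for $r\ge2$. Put
$$
F_n(z)=\lambda\big(n\phi(|z|/n)\big)^{\alpha-1}z.
$$
Each $F_n$ is globally Lipschitz, and (4.1) holds uniformly in $n$. We have $F_n=\nabla\Phi_n$ with $0\le\lambda\Phi_n(z)\le|z|^{\alpha+1}$.

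Let $K<\infty$. The Picard iteration for (2.3) with $h=-iF_n(u)$ converges in $C([0,T];L^2)$ by (2.5). By Lemma 2.4 a) and Gronwall's lemma, the iterates are bounded in $L^p(\Omega;L^\infty_tH^1)$. The limit $u=u^{n,K}$ is therefore a solution and satisfies (2.7).

*Step 2: the energy.* Apply Itô's formula to $\int\Phi_n(\Pi_Lu)$ and let $L\to\infty$. The noise terms cancel because $\operatorname{div}X_m=0$, and we obtain
$$
d\int\Phi_n(u)=\operatorname{Re}\langle F_n(u),i\Delta u\rangle\,dt.
$$
In the differential of
$$
\mathcal H=C_0+\tfrac12\|\nabla u\|^2+\int\Phi_n(u),
$$
this cancels the term of (2.7) containing $h$.

For a suitable $C_0$, we have $\|u\|_{H^1}^2\lesssim\mathcal H$. This follows from mass conservation and, if $\lambda=-1$, from the Gagliardo–Nirenberg inequality and $\alpha<\frac73$. By (2.2), $\mathcal H$ has drift $O(\mathcal H)$ and quadratic variation of density $O(\mathcal H^2)$. Hence
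$$
\sup_{n,K}\ \mathbb E\sup_{t\le T}\|u^{n,K}(t)\|_{H^1}^p<\infty.\tag{4.6}
$$

*Step 3: passage to the limit.* For fixed $n$, the proof of Lemma 2.4 c) applies with an additional Gronwall term. So $u^{n,K}$ converges in $L^p(\Omega;C([0,T];L^2))$ to a solution $u^n$ with $K=\infty$, which inherits (4.6). By Proposition 4.1, the variables $\int_0^T\|u^n\|_\infty^q\,dt$ are bounded in probability.

For $n<n'$, we have $|F_n(z)-F_{n'}(z)|\lesssim n^{\alpha-5}|z|^5$. Thus $w=u^n-u^{n'}$ satisfies
$$
\frac d{dt}\|w\|^2\lesssim\big(1+\|u^n\|_\infty^q+\|u^{n'}\|_\infty^q\big)\|w\|^2+n^{\alpha-5}\|w\|_6\|u^n\|_6^5.
$$
It follows that $u^n$ converges in probability in $C([0,T];L^2)$. The limit is adapted to the Brownian filtration and obeys the bound in (4.6), so its paths are weakly continuous in $H^1$. Testing the equation against smooth functions, we pass to the limit and obtain a strong solution of (1.1). It is unique by Theorem 1.2. ∎

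**Remark 4.2.** The two restrictions on $\theta$ have different roles. The condition $\theta>1$ keeps the energy finite, and $\theta<\frac32$ provides enough scattering by time $1/N$. In dimension $d$, the term $(N/k)^3$ in Proposition 3.4 becomes $(N/k)^d$ with $k<N^{1/2}$, which is smaller than $N^2$ only if $d\le3$. The argument therefore does not reach $d\ge4$. Nor does it cover the critical power $\alpha=5$, spatially smooth noise, or the equation without noise.

## References

[1] G. Bal, A. Nair, *Complex Gaussianity of long-distance random wave processes*, arXiv:2402.17107.

[2] V. Barbu, M. Röckner, D. Zhang, *Stochastic nonlinear Schrödinger equations: no blow-up in the non-conservative case*, J. Differential Equations 263 (2017).

[3] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.

[4] Z. Brzeźniak, B. Ferrario, M. Maurelli, M. Zanella, *Global well posedness and ergodic results in regular Sobolev spaces for the nonlinear Schrödinger equation with multiplicative noise and arbitrary power of the nonlinearity*, arXiv:2406.19214.

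[5] Z. Brzeźniak, F. Hornung, L. Weis, *Martingale solutions for the stochastic nonlinear Schrödinger equation in the energy space*, Probab. Theory Related Fields 174 (2019).

[6] Z. Brzeźniak, F. Hornung, L. Weis, *Uniqueness of martingale solutions for the stochastic nonlinear Schrödinger equation on 3d compact manifolds*, arXiv:1808.10619.

[7] Z. Brzeźniak, A. Millet, *On the stochastic Strichartz estimates and the stochastic nonlinear Schrödinger equation on a compact Riemannian manifold*, Potential Anal. 41 (2014).

[8] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[9] N. Burq, P. Gérard, N. Tzvetkov, *Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schrödinger equations*, Ann. Sci. École Norm. Sup. 38 (2005).

[10] K. Cheung, R. Mosincat, *Stochastic nonlinear Schrödinger equations on tori*, Stoch. PDE Anal. Comput. 7 (2019).

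[11] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

[12] D. Dawson, G. Papanicolaou, *A random wave process*, Appl. Math. Optim. 12 (1984).

[13] A. Debussche, Y. Tsutsumi, *1D quintic nonlinear Schrödinger equation with white noise dispersion*, J. Math. Pures Appl. 96 (2011).

[14] S. Eswarathasan, J. Toth, *Averaged pointwise bounds for deformations of Schrödinger eigenfunctions*, Ann. Henri Poincaré 14 (2013).

[15] F. Flandoli, L. Galeati, D. Luo, *Delayed blow-up by transport noise*, Comm. Partial Differential Equations 46 (2021).

[16] F. Flandoli, M. Gubinelli, E. Priola, *Well-posedness of the transport equation by stochastic perturbation*, Invent. Math. 180 (2010).

[17] A. Hassell, T. Tao, J. Wunsch, *A Strichartz inequality for the Schrödinger equation on nontrapping asymptotically conic manifolds*, Comm. Partial Differential Equations 30 (2005).

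[18] S. Herr, *The quintic nonlinear Schrödinger equation on three-dimensional Zoll manifolds*, Amer. J. Math. 135 (2013).

[19] X. Huang, C. Sogge, *Strichartz estimates for the Schrödinger equation on compact manifolds with nonpositive sectional curvature*, preprint (2024).

[20] A. Ionescu, B. Pausader, *The energy-critical defocusing NLS on $\mathbb T^3$*, Duke Math. J. 161 (2012).

[21] H. Koch, D. Tataru, *Dispersive estimates for principally normal pseudodifferential operators*, Comm. Pure Appl. Math. 58 (2005).

[22] Y. Le Jan, O. Raimond, *Integration of Brownian vector fields*, Ann. Probab. 30 (2002).

[23] B. Pausader, N. Tzvetkov, X. Wang, *Global regularity for the energy-critical NLS on $\mathbb S^3$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014).

[24] C. Prévôt, M. Röckner, *A Concise Course on Stochastic Partial Differential Equations*, Lecture Notes in Math. 1905, Springer, 2007.

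[25] M. Spitz, D. Zhang, Z. Zhao, *Regularization by noise for the energy- and mass-critical nonlinear Schrödinger equations*, arXiv:2505.05421.

[26] D. Zhang, *Strichartz and local smoothing estimates for stochastic dispersive equations with linear multiplicative noise*, SIAM J. Math. Anal. 54 (2022).
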